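\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Loss}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\im}{\mathrm{Im}\,}
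\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Learning Neural Networks with Distribution Shift:\\ Log-Concave Marginals and Tight Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give testable learners with distribution shift (TDS learners) for Lipschitz neural networks under every isotropic log-concave training marginal, and more generally under every centered marginal that satisfies a Poincar\'e inequality. For $k$ first-layer neurons and excess error $\eps$, the running time is $d^{\tilde O(k^2/\eps^2)}$. For subgaussian marginals the exponent is $O(k^2/\eps^2)$, and we prove a matching statistical query lower bound for Lipschitz functions of $k$ directions. The earlier algorithms of Chandrasekaran, Klivans, Lee and Stavropoulos require strictly sub-exponential tails, or bounded support together with hypercontractivity. We also remove the hypercontractivity assumption from their bounded-support theorem, and in all cases we lower the error from $\opt+\lambda+\eps$ to the optimal $\lambda+\eps$.

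Under log-concave marginals, polynomial approximators can require degree exponential in $1/\eps$. We avoid this by showing that a Poincar\'e random vector is the sum of a vector dominated by a Gaussian and a vector of small covariance, and that a decomposition with the same low-order moment bounds can be learned from unlabeled data. As a by-product, halfspaces are agnostically learnable under isotropic log-concave marginals in time $d^{\tilde O(1/\eps^2)}$. The best previous bound was doubly exponential in $1/\eps$.
\end{abstract}

\section{Introduction}

Predictors are often trained on one distribution and used on another. In the TDS model of \cite{KSV24}, a learner may decline to predict when the two marginals differ. Whenever it does predict, it must be accurate, whatever the test distribution is.

Chandrasekaran, Klivans, Lee and Stavropoulos \cite{CKLS25} extended this model to regression and proved two general theorems, both of which apply to neural networks. The first (their Theorem 3.6) treats training marginals that are bounded and hypercontractive. The second (their Theorem 4.6) treats marginals with tails $\exp(-\Omega(r^{1+\gamma}))$ for some $\gamma>0$. Its running time has an exponent of the form $(k/\eps)^{O(1/\gamma)}$, where $k$ is the width of the first layer.

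Neither theorem covers general log-concave marginals, whose tails may be exactly exponential. There is a real obstacle here. Under the two-sided exponential law, polynomials of degree $\ell$ approximate Lipschitz functions only at the rate $1/\log\ell$ \cite{FGR78,BK25}. Accordingly, even without distribution shift, the known algorithms with optimal error under log-concave marginals take time doubly exponential in $1/\eps$ \cite{KKMS08,KKM13,KW25}.

We show that this obstacle disappears if one first applies a suitable nonlinear map to the input. Log-concave marginals then cost only a logarithmic factor more in the exponent than the Gaussian, for which we determine the exponent up to a constant.

\medskip\noindent\textbf{Regression Setting.}
Let $\D$ and $\D'$ be training and test distributions on $\R^d\times[-M,M]$, where $M\ge1$, with marginals $\D_x$ and $\D'_x$. Write $\Loss_\D(h)=(\E_\D[(y-h(x))^2])^{1/2}$. For a class $\F$, put
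\[
\opt=\inf_{f\in\F}\Loss_\D(f),\qquad \lambda=\inf_{f\in\F}\big[\Loss_\D(f)+\Loss_{\D'}(f)\big].
\]

\begin{definition}[TDS Regression]
A learner is given i.i.d.\ samples from $\D$ and from $\D'_x$. It either rejects, or accepts and returns a hypothesis $h$. It \emph{TDS learns $\F$ with error $\alpha$} if the following hold.
\begin{enumerate}
\item (Soundness) The probability that it accepts and $\Loss_{\D'}(h)>\alpha$ is at most $\delta$.
\item (Completeness) When $\D'_x=\D_x$, the probability that it rejects is at most $\delta$.
\end{enumerate}
\end{definition}

In \cite{CKLS25} the target is $\alpha=\opt+\lambda+\eps$. We achieve $\alpha=\lambda+\eps$. The term $\lambda$ cannot be reduced for any class containing $0$. Indeed, take equal marginals, training labels $0$ and independent random test labels $\pm a$. Then $\lambda\le a$, while every hypothesis has test loss at least $a$.

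\subsection{Our Results}

Let $\J_{k,L}$ be the class of functions $x\mapsto g(Ux)$, where $U\in\R^{k\times d}$ has orthonormal rows and $g$ is $L$-Lipschitz, $L\ge1$. This class contains the networks studied in \cite{CKLS25}. A network of depth $t\ge2$ computes $f=f_t$, where $f_1(x)=W^{(1)}x$ and $f_i=W^{(i)}\sigma(f_{i-1})$. We assume that $W^{(1)}$ has $k$ rows of Euclidean norm at most $1$, and that all later rows have $\ell_1$ norm at most $W$, where $W\ge1$. If the activations are $1$-Lipschitz, then $f\in\J_{k,W^{t-1}}$.

The distribution classes in the next theorem are defined in Section~\ref{sec:prelim}. The value $\gamma=1$ corresponds to subgaussian tails and $\gamma=0$ to exponential tails.

\begin{theorem}[Unbounded Marginals]\label{thm:main}
Let $s=kL/\eps$. The class $\J_{k,L}$ can be TDS learned with error $\lambda+\eps$ in time $(dM\ell)^{O(\ell)}\,\poly(\log(1/\delta))$, where
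\begin{enumerate}
\item[(a)] $\ell=O(s^2\log s+\log M)$ if $\D_x$ is Poincar\'e, and in particular if it is isotropic and log-concave;
\item[(b)] $\ell=O(s)^{1+1/\gamma}+O(\log M)$ if $\D_x$ is $\gamma$-subexponential with $0<\gamma\le1$;
\item[(c)] $\ell=e^{O(s)}\log(2M)$ if $\D_x$ is $0$-subexponential.
\end{enumerate}
\end{theorem}

The learner needs to know which case holds, but not the marginal itself. Sigmoid networks admit better exponents, shown in Table~\ref{tab}.

\begin{table}[ht]
\centering\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|c|}
\hline
Training marginal & Lipschitz nets, \cite{CKLS25} & Lipschitz nets, here & Sigmoid nets, here\\
\hline\hline
Subgaussian & $\poly(k/\eps)$ & $O(k^2/\eps^2)$ & $O(k^2\log^2\frac1\eps)$\\ \hline
$\gamma$-subexponential, $\gamma>0$ & $(k/\eps)^{O(1/\gamma)}$ & $O(k/\eps)^{1+1/\gamma}$ & $O(k\log\frac1\eps)^{1+1/\gamma}$\\ \hline
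Log-concave, Poincar\'e & not covered & $O(\frac{k^2}{\eps^2}\log\frac k\eps)$ & $O(k^2\log^3\frac k\eps)$\\ \hline
$0$-subexponential & not covered & $e^{O(k/\eps)}$ & $(1/\eps)^{O(k)}$\\ \hline
\end{tabular}
\caption{The exponent of $d$ in the running time, for constant $M$, $W$ and $t$.}\label{tab}
\end{table}

The standard Gaussian satisfies both (a) and (b). The following lower bound therefore shows that, among statistical query (SQ) algorithms, the subgaussian exponent is optimal up to a constant and the log-concave exponent is optimal up to $O(\log s)$. It holds even for the weaker error benchmark.

\begin{theorem}[Lower Bound]\label{thm:lower}
There is a constant $c>0$ with the following property. Let $k,L\ge1$ and $\eps\le c$, and let $d$ be large enough in terms of these. Suppose that an SQ algorithm TDS learns $\J_{k,L}$ under $\D_x=\mathcal N(0,I_d)$ with error $\opt+\lambda+\eps$, for $M=1$ and $\delta=1/10$. Then it makes more than $2^{d^{1/5}}$ queries, or some query of tolerance less than $d^{-ck^2L^2/\eps^2}$.
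\end{theorem}

For bounded marginals, we show that no further assumption is needed (Corollary~\ref{cor:bounded}). In particular, one-hidden-layer sigmoid networks are TDS learnable in fully polynomial time under \emph{every} training marginal on the unit ball. Finally, our method gives a new bound for a classical problem without distribution shift.

\begin{corollary}[Halfspaces]\label{cor:halfspaces}
Under any isotropic log-concave marginal, halfspaces can be agnostically learned to within $\eps$ of the optimal misclassification rate in time $(d/\eps)^{O(\log(1/\eps)/\eps^2)}\,\poly(\log(1/\delta))$.
\end{corollary}

The SQ lower bound for this problem is $d^{\Omega(1/\eps^2)}$, already for the Gaussian \cite{DKPZ21}.

We leave three questions open. We do not know whether the factor $\log s$ in (a) is needed, or whether (c) holds with $\ell=\poly(s)$. Also, Theorem~\ref{thm:lower} concerns the whole class $\J_{k,L}$, and networks with bounded weights may allow a better dependence on $k$.

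\subsection{Our Techniques}

\noindent\textbf{Additive Testing in Feature Space.}
The test in \cite{CKLS25} compares two kernel matrices multiplicatively, which is why it needs hypercontractivity. We compare second moment operators additively, in the feature space itself. This is enough because the hypothesis and the ground truth both have bounded norm there. The term $\opt$ disappears because least squares over a ball is a projection onto a convex set.

\medskip\noindent\textbf{Removing Heavy Tails without Removing Points.}
Consider a product of two-sided exponential laws. In high dimension almost every point has some large coordinate, so discarding outliers does not give subgaussian tails at a dimension-free scale. One can instead truncate each coordinate, which barely changes any linear form.

We prove that every Poincar\'e distribution has a substitute for this truncation. There is a map $\phi$ such that $x-\phi(x)$ has covariance at most $\eta^2I$, while $\phi(x)$ is dominated in convex order by a Gaussian of variance $O(\log(1/\eta))$. A Lipschitz function of a few directions hardly distinguishes $x$ from $\phi(x)$, and as a function of $\phi(x)$ it has low-degree approximators.

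\medskip\noindent\textbf{Learning the Map.}
The map is constructed from the unknown distribution. To learn a replacement, we relax the moment constraints on $\phi(x)$ to pseudo-moments. The relaxed constraints remain convex in $\phi$, so an online gradient method can satisfy all of them at once. On the test marginal we only need to check second moments of the resulting features.

\subsection{Related Work}

\noindent\textbf{Learning with Distribution Shift.}
The closest work is \cite{CKLS25}, whose kernels come from \cite{SSS11,GKKT17}. Later work treats classification, through sandwiching polynomials \cite{KSV26,CGKSV26}. For functions of halfspaces under log-concave marginals, the degree in \cite{CGKSV26} is exponential in $1/\eps$. Stavropoulos \cite{Sta26} recently obtained the benchmark $\lambda+\eps$ for classification, using multiaccuracy. Comparing second moments is the standard way to bound discrepancy for the squared loss \cite{CM14}, and our test statistic is the maximum mean discrepancy \cite{GBRSS12} of the squared kernel.

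SQ lower bounds of $d^{\Omega(1/\eps)}$ and $d^{\Omega(1/\eps^2)}$ for TDS classification problems appear in \cite{Sta26} and \cite{DIKM26}, respectively. Ours uses the hidden-subspace framework of \cite{DKS17,DKPZ21}, with a lattice in the hidden subspace as in \cite{BRST21}.

\medskip\noindent\textbf{Learning under Log-Concave Marginals.}
For halfspaces, the best bound we know of for optimal error is $d^{2^{\poly(1/\eps)}}$ \cite{KKMS08,KKM13}. Diakonikolas, Kane and Ma \cite{DKM26} give much faster algorithms that lose a constant factor in the error. Koehler and Wu \cite{KW25} approximate band-limited functions by polynomials under sub-exponential laws and obtain agnostic learners. Cases (b) and (c) of Theorem~\ref{thm:main} follow their idea of passing through band-limited functions. What we add in those cases is a pointwise error bound that can be tested, and in (b) the sharp dependence on $k$ for subgaussian marginals.

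\medskip\noindent\textbf{Gaussian Comparison and Certifiable Moments.}
Our decomposition combines two known tools. One is the forward--backward martingale method of \cite{LZ88,NPSS06}. The other is the proximal sampler \cite{LST21}, whose contraction under a Poincar\'e inequality was shown in \cite{CCSW22}. Eldan and Lehec \cite{EL14} compare log-concave vectors with Gaussians at a dimension-dependent loss. Pseudo-moment bounds are known for Poincar\'e \cite{KS17}, subgaussian \cite{DHPT25} and log-concave \cite{Sto26} distributions. Those results certify the moments of $x$ itself, which in the log-concave case grow too quickly for our purpose.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\eps,\delta\in(0,1/2)$ and $k\le d$. We write $\|h\|_\D=(\E_\D[h(x)^2])^{1/2}$, and $\|\cdot\|_F$ denotes the Hilbert--Schmidt norm. We count arithmetic operations and treat convex programs as solved exactly. Solving them to accuracy inverse polynomial in the running time would only change constants.

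\medskip\noindent\textbf{Distributional Assumptions.}
A distribution on $\R^d$ is \emph{Poincar\'e} if it has mean zero and $\Var(u)\le\E\|\nabla u\|^2$ for all smooth Lipschitz functions $u$. It is \emph{$\gamma$-subexponential}, for $\gamma\in[0,1]$, if $(\E|w\cdot x|^q)^{1/q}\le q^{1/(1+\gamma)}$ for all unit vectors $w$ and all $q\ge1$. Other constants in these definitions are handled by rescaling $x$, which rescales $L$. Up to such a rescaling, the case $\gamma>0$ is the tail condition of \cite{CKLS25}.

Log-concave distributions are covered through the recently proved Kannan--Lov\'asz--Simonovits conjecture. Our results for Poincar\'e marginals do not depend on it.

\begin{fact}[\cite{BKL26,BK26}]\label{fact:kls}
There is a universal constant $C$ such that every isotropic log-concave distribution satisfies $\Var(u)\le C\,\E\|\nabla u\|^2$ for all smooth Lipschitz $u$.
\end{fact}

\begin{fact}[\cite{Pin94}]\label{fact:pinelis}
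Let $\xi_1,\dots,\xi_N$ be martingale differences in a separable Hilbert space with $\|\xi_i\|\le a$. Then $\|\sum_i\xi_i\|\le a\sqrt{2N\log(2/\delta)}$ with probability at least $1-\delta$.
\end{fact}

\section{Bounded Training Marginals}\label{sec:bounded}

We first prove a general theorem about bounded feature maps. It is stated with some extra flexibility, because Section~\ref{sec:unbounded} will reduce the unbounded case to it.

\subsection{TDS Regression via Second Moments}

\begin{assumption}\label{ass:features}
We are given parameters $A,B\ge1$, a set $\X\subseteq\R^d$, and a map $\psi$ from $\R^d$ to a separable Hilbert space. The map vanishes outside $\X$ and satisfies $\|\psi(x)\|^2\le A$. Membership in $\X$ and the kernel $\mathcal K(x,x')=\ip{\psi(x)}{\psi(x')}$ can be computed in time $T$. Moreover:
\begin{enumerate}
\item $\Pr_\D[x\notin\X]\le\eps^2/M^2$.
\item For each $f\in\F$ there are a vector $v$ and a positive semidefinite operator $P$, with $\|v\|^2\le B$ and $\|P\|_F\le B$, such that $\E_\D\ip{\psi(x)}{P\psi(x)}\le\eps^2$ and
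\[
(f(x)-\ip v{\psi(x)})^2\le\eps^2+\ip{\psi(x)}{P\psi(x)}\qquad\text{for all }x\in\X.
\]
\end{enumerate}
\end{assumption}

Uniform approximation on $\X$ is the case $P=0$. In general the approximation may be poor at some points, as long as its error is bounded by a quadratic form that we can monitor.

\begin{theorem}[TDS Learning via Second Moments]\label{thm:kernel}
Under Assumption~\ref{ass:features}, Algorithm~\ref{alg:kernel} TDS learns $\F$ with error $\lambda+12\eps$. It uses $N=O((AB+M^2)^2\eps^{-4}\log(1/\delta))$ samples from each distribution and runs in time $T\cdot\poly(N,d)$.
\end{theorem}

\begin{algorithm}[ht]
\caption{TDS Regression via Second Moments}\label{alg:kernel}
Draw $(x_i,y_i)_{i\le N}$ from $\D$ and $(x'_i)_{i\le N}$ from $\D'_x$\;
Let $\hat\Sigma=\frac1N\sum_i\psi(x_i)^{\otimes2}$ and $\hat\Sigma'=\frac1N\sum_i\psi(x'_i)^{\otimes2}$\;
\textbf{Reject} if more than a $2\eps^2/M^2$ fraction of the $x_i'$ lie outside $\X$\;
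\textbf{Reject} if $\|\hat\Sigma-\hat\Sigma'\|_F>2\eps^2/B$\;
Let $\hat v$ minimize $\sum_i(y_i-\ip v{\psi(x_i)})^2$ subject to $\|v\|^2\le B$\;
\textbf{Accept} and return $h(x)=\ip{\hat v}{\psi(x)}$\;
\end{algorithm}

\begin{proof}
Let $\Sigma$ and $\Sigma'$ be the expectations of $\hat\Sigma$ and $\hat\Sigma'$. Let $\hat b=\frac1N\sum_iy_i\psi(x_i)$ and $b=\E\hat b$. By Fact~\ref{fact:pinelis}, with probability at least $1-\delta$,
\[
\|\hat\Sigma-\Sigma\|_F\le\eps^2/B,\qquad\|\hat\Sigma'-\Sigma'\|_F\le\eps^2/B,\qquad\|\hat b-b\|\le\eps^2/\sqrt B,
\]
and the fraction of test points outside $\X$ is within $\eps^2/M^2$ of its expectation. We condition on this event.

\medskip\noindent\textbf{Completeness.} If the marginals agree, then $\Sigma=\Sigma'$ and both tests pass.

\medskip\noindent\textbf{Soundness.} Acceptance implies $\|\Sigma-\Sigma'\|_F\le4\eps^2/B$ and $\Pr_{\D'}[x\notin\X]\le3\eps^2/M^2$. Fix $f\in\F$, take $v$ and $P$ from the assumption, and put $p=\ip v\psi$. Then $\ip P\Sigma\le\eps^2$ and $\ip P{\Sigma'}\le5\eps^2$. Since $p$ vanishes outside $\X$, we have $y-p=\ind_\X(y-f)+\ind_\X(f-p)+\ind_{\X^c}\,y$. The triangle inequality gives
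\begin{equation}\label{eq:pf}
\Loss_\D(p)\le\Loss_\D(f)+(\sqrt2+1)\eps,\qquad\Loss_{\D'}(p)\le\Loss_{\D'}(f)+(\sqrt6+\sqrt3)\eps.
\end{equation}
Optimality of $\hat v$ over the ball gives $\ip{\hat\Sigma\hat v-\hat b}{\hat v-v}\le0$. As $\|\hat v-v\|\le2\sqrt B$, it follows that
\[
\E_\D[(h-y)(h-p)]=\ip{\Sigma\hat v-b}{\hat v-v}\le4\eps^2.
\]
Expanding the square of $p-y=(h-y)-(h-p)$ now yields $\|h-p\|_\D^2\le\Loss_\D(p)^2+8\eps^2$. Passing to the test marginal,
\[
\|h-p\|_{\D'}^2\le\|h-p\|_\D^2+\|\Sigma-\Sigma'\|_F\,\|\hat v-v\|^2\le\Loss_\D(p)^2+24\eps^2.
\]
Hence $\Loss_{\D'}(h)\le\Loss_{\D'}(p)+\Loss_\D(p)+5\eps$. By \eqref{eq:pf}, this is at most $\Loss_{\D'}(f)+\Loss_\D(f)+12\eps$. Take the infimum over $f$.

\medskip\noindent\textbf{Efficient Implementation.} We have
\[
N^2\|\hat\Sigma-\hat\Sigma'\|_F^2=\sum_{i,j}\big[\mathcal K(x_i,x_j)^2+\mathcal K(x'_i,x'_j)^2-2\mathcal K(x_i,x'_j)^2\big].
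\]
Projecting $v$ onto the span of the $\psi(x_i)$ preserves its empirical loss and does not increase its norm. So $\hat v$ is found by a convex quadratic program in $N$ variables.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:bounded}
Let $\D_x$ be any distribution on the ball of radius $R$. Suppose that on this ball $\|\psi\|^2\le A$, and every $f\in\F$ is uniformly within $\eps$ of some $\ip v\psi$ with $\|v\|^2\le B$. Then $\F$ can be TDS learned with error $\lambda+12\eps$ in time $T\cdot\poly(d,A,B,M,1/\eps,\log(1/\delta))$.

In particular, for $R=1$, sigmoid networks of depth $2$ and any width can be TDS learned with error $\lambda+\eps$ from $O((W+M)^4\eps^{-4}\log(1/\delta))$ samples, in time polynomial in this number and in $d$.
\end{corollary}

\begin{proof}
For the first claim, let $\X$ be the ball, set $\psi=0$ outside it, and take $P=0$.

For the second, the sigmoid $\sigma(z)=1/(1+e^{-z})$ has modulus at most $1$ when $|\im z|\le\pi/2$. Its Taylor coefficients therefore satisfy $|a_j|\le(2/\pi)^j$. Use the features $\psi(x)=(0.8^jx^{\otimes j})_{j\ge0}$, a variant of those in \cite{SSS11}. Their kernel is $1/(1-0.64\,x\cdot x')$, so $A\le3$. The neuron $\sigma(w\cdot x)$ is represented exactly by $(a_j0.8^{-j}w^{\otimes j})_{j\ge0}$, which has squared norm at most $3$. Thus $B=3W^2$ suffices.
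\end{proof}

The first claim is Theorem 3.6 of \cite{CKLS25} with the hypercontractivity assumption deleted and the error improved. All applications of that theorem therefore hold for arbitrary bounded marginals.

\section{Unbounded Distributions}\label{sec:unbounded}

\subsection{Additional Preliminaries}

A continuous function $F:\R^k\to[-H,H]$ is \emph{$(H,\Omega)$-band-limited} if its distributional Fourier transform is supported in the ball of radius $\Omega$. By the Paley--Wiener--Schwartz theorem and the Phragm\'en--Lindel\"of principle, such an $F$ extends to an entire function with
\begin{equation}\label{eq:pw}
|F(z)|\le He^{\Omega\|\im z\|}\qquad(z\in\mathbb C^k).
\end{equation}

We also need to pass from one direction to $k$ directions. For any random vector $Z\in\R^d$ and any $U\in\R^{k\times d}$ with orthonormal rows,
\begin{equation}\label{eq:norm}
\E\|UZ\|^{2j}\le2^{k+j}\sup_{\|w\|=1}\E(w\cdot Z)^{2j}.
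\end{equation}
Indeed, for a uniformly random unit vector $u\in\R^k$ we have $\|z\|^{2j}=\E_u(u\cdot z)^{2j}\prod_{i=0}^{j-1}\frac{k+2i}{1+2i}$. The product is at most $\prod_{i=0}^{j-1}\frac{k+i}{1+i}=\binom{k+j-1}j\le2^{k+j}$.

\subsection{TDS Regression via a Learned Feature Map}

\begin{assumption}\label{ass:band}
There are $L,H,\Omega\ge1$ such that every $f\in\F$ has the form $g(Ux)\in\J_{k,L}$, where $\|g-F\|_\infty\le\eps$ for some $(H,\Omega)$-band-limited function $F$.
\end{assumption}

Put $\eta=\eps/(2L\sqrt k)$, $n=\lceil\log_2(1/\eta)\rceil$ and $m_0=k+\log_2(2H/\eps)$. Define $\ell=4m$, where
\[
m=\begin{cases}
\lceil121\,\Omega^2n+m_0\rceil&\text{in case (a): $\D_x$ is Poincar\'e,}\\
\lceil(16\,\Omega)^{1+1/\gamma}+m_0\rceil&\text{in case (b): $\D_x$ is $\gamma$-subexponential, $\gamma>0$,}\\
\lceil100\,e^{33\Omega}m_0\rceil&\text{in case (c): $\D_x$ is $0$-subexponential.}
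\end{cases}
\]

\begin{theorem}[TDS Learning via a Learned Feature Map]\label{thm:band}
Under Assumption~\ref{ass:band}, in each of the three cases, Algorithm~\ref{alg:band} TDS learns $\F$ with error $\lambda+36\eps$ in time $(d\ell LHM/\eps)^{O(\ell)}\,\poly(\log(1/\delta))$.
\end{theorem}

\begin{algorithm}[ht]
\caption{TDS Regression via a Learned Feature Map}\label{alg:band}
Let $\X$ be the ball of radius $R=\sqrt{2d}\,M/\eps$\;
In case (a), compute $\phi$ by Lemma~\ref{lem:learn} with failure probability $\delta/2$. Otherwise let $\phi(x)=x$\;
Define $\psi(x)=\ind_\X(x)\cdot\big(x-\phi(x),\,1,\,\phi(x),\,\phi(x)^{\otimes2},\dots,\phi(x)^{\otimes\ell}\big)$\;
Run Algorithm~\ref{alg:kernel} on fresh samples with $\psi$, accuracy $3\eps$, failure probability $\delta/2$, and $A,B=(d\ell LHM/\eps)^{O(\ell)}$\;
\end{algorithm}

The proof rests on three lemmas. The first shows that a good map exists, the second learns one, and the third supplies the polynomials.

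\medskip\noindent\textbf{Decomposing a Poincar\'e vector.}
Below, $G$ denotes a standard Gaussian vector in $\R^d$.

\begin{lemma}[Decomposition]\label{lem:decomp}
Let $X$ be Poincar\'e and let $n\ge1$ be an integer. There is a measurable map $\phi^*:\R^d\to\R^d$ such that
\begin{enumerate}
\item $\E\big(w\cdot(X-\phi^*(X))\big)^2\le4^{-n}$ for every unit vector $w$;
\item $\E\,\Phi(\phi^*(X))\le\E\,\Phi(\sqrt n\,G)$ for every convex function $\Phi:\R^d\to[0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=X+G$, with $G$ independent of $X$. Define $\mathcal Tu(x)=\E\,u(x+G)$, so that $\mathcal Tu(X)=\E[u(Y)\mid X]$. The adjoint of $\mathcal T$ is given by $\mathcal T^*u(Y)=\E[u(X)\mid Y]$, and both operators preserve means.

For bounded $u$, the function $\mathcal Tu$ is smooth and Lipschitz, with $\nabla\mathcal Tu(x)=\E[u(x+G)\,G]$. Bessel's inequality gives $\|\nabla\mathcal Tu(x)\|^2\le\Var(u(x+G))$. By the Poincar\'e inequality and the law of total variance,
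\[
\Var(\mathcal Tu(X))\le\E\,\Var(u(Y)\mid X)=\Var(u(Y))-\Var(\mathcal Tu(X)).
\]
Bounded functions are dense in $L_2$, so $\mathcal T$ has norm at most $2^{-1/2}$ on functions of mean zero. Hence $\mathcal T\mathcal T^*$ has norm at most $1/2$ on such functions.

Now let $X_0=X$. For $j=1,\dots,n$, put $Y_j=X_{j-1}+G_j$ with a fresh standard Gaussian $G_j$, and draw $X_j$ from the conditional law of $X$ given $Y=Y_j$. The sequence $(X_0,Y_1,X_1,\dots,Y_n,X_n)$ is a Markov chain. Each pair $(X_{j-1},Y_j)$ and each pair $(X_j,Y_j)$ has the law of $(X,Y)$, so the chain has the same law as its reversal. It follows that the vectors $G'_j=Y_j-X_j$ are also i.i.d.\ standard Gaussians. Summing the identities $X_{j-1}-X_j=G'_j-G_j$ gives
\[
X_0-X_n=\sum_jG'_j-\sum_jG_j.
\]
Define $\phi^*(X_0)=\E[\sum_jG'_j\mid X_0]$. The second claim is then Jensen's inequality.

The $G_j$ are independent of $X_0$, so $X_0-\phi^*(X_0)=\E[X_n\mid X_0]$. Thus $w\cdot(X_0-\phi^*(X_0))$ is obtained by applying $(\mathcal T\mathcal T^*)^n$ to the function $x\mapsto w\cdot x$. That function has mean zero and, by the Poincar\'e inequality, variance at most $1$. This proves the first claim.
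\end{proof}

\noindent\textbf{Learning the decomposition.}
The next lemma recovers the two moment bounds that we need from unlabeled samples.

\begin{lemma}[Learning the Map]\label{lem:learn}
Let $\D_x$ be Poincar\'e, let $\X$ be the ball of radius $R\ge1$, and let $m\ge1$, $\eta\in(0,1)$ and $n=\lceil\log_2(1/\eta)\rceil$. From samples of $\D_x$ one can construct a map $\phi$ on $\X$, with $\|\phi\|\le R'=R\sqrt{nd}/\eta$, such that with probability at least $1-\delta$, for all unit vectors $w$,
\[
\E\big[\ind_\X\,(w\cdot(x-\phi(x)))^2\big]\le4\eta^2,\qquad\E\big[\ind_\X\,(w\cdot\phi(x))^{2m}\big]\le4(2mn)^m.
\]
Constructing and evaluating $\phi$ take time $(dmR/\eta)^{O(m)}\,\poly(\log(1/\delta))$.
\end{lemma}

\begin{proof}
Let $\mathcal P_j$ be the set of symmetric tensors of order $2j$ that are positive semidefinite with trace $1$ when viewed as $d^j\times d^j$ matrices. This set is convex and compact, lies in the Frobenius unit ball, and contains $w^{\otimes2j}$ for every unit vector $w$.

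For $V\in\mathcal P_m$, the function $u\mapsto\ip V{u^{\otimes2m}}$ is nonnegative. It is also convex, because its second derivative in the direction $a$ equals
\[
2m(2m-1)\,\big(u^{\otimes(m-1)}\otimes a\big)^\top V\,\big(u^{\otimes(m-1)}\otimes a\big)\ge0.
\]
By Wick's formula and the symmetry of $V$, we have $\E\ip V{G^{\otimes2m}}=(2m-1)!!\le(2m)^m$.

\emph{Best responses.} For $\theta\in\mathcal C=\mathcal P_1\times\mathcal P_m$, define
\[
z(x,u)=\Big(\frac{(x-u)^{\otimes2}}{\eta^2},\ \frac{u^{\otimes2m}}{(2mn)^m}\Big),\qquad J_\theta(x,u)=\ip\theta{z(x,u)}+\frac{\|u\|^2}{nd}.
\]
The function $J_\theta(x,\cdot)$ is a strongly convex polynomial and a sum of three nonnegative terms. Let $\phi_\theta(x)$ be its minimizer. For $x\in\X$ we have $J_\theta(x,0)\le R^2/\eta^2$, so $\|\phi_\theta(x)\|\le R'$.

Now substitute $u=\phi^*(x)$ from Lemma~\ref{lem:decomp}. The first of the three terms has expectation at most $1$ by part 1 of that lemma, since every element of $\mathcal P_1$ is an average of matrices $ww^\top$. Each of the other two has expectation at most $1$ by part 2. Since $\phi_\theta$ does at least as well at every point,
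\begin{equation}\label{eq:value}
\E\big[\ind_\X\,\ip\theta{z(x,\phi_\theta(x))}\big]\le3\qquad\text{for every }\theta\in\mathcal C.
\end{equation}

\emph{Online gradient ascent.} Let $Z=(R+R')^2/\eta^2+(R')^{2m}$, which bounds $\|z(x,\phi_\theta(x))\|$ on $\X$. Start from any $\theta_1\in\mathcal C$. For $i=1,\dots,N$, draw a fresh $x_i\sim\D_x$ and put $z_i=\ind_\X(x_i)\,z(x_i,\phi_{\theta_i}(x_i))$. Let $\theta_{i+1}$ be the Euclidean projection of $\theta_i+z_i/(Z\sqrt N)$ onto $\mathcal C$, which is computed by a semidefinite program. The regret bound of \cite{Zin03} gives $\sum_i\ip{\theta-\theta_i}{z_i}=O(Z\sqrt N)$ for all $\theta\in\mathcal C$.

Let $\bar z_i=\E[z_i\mid x_1,\dots,x_{i-1}]$. For every $\theta\in\mathcal C$,
\[
\sum_i\ip\theta{\bar z_i}=\sum_i\ip{\theta_i}{\bar z_i}+\sum_i\ip{\theta-\theta_i}{z_i}+\sum_i\ip{\theta_i}{z_i-\bar z_i}+\Big\langle\theta,\sum_i(\bar z_i-z_i)\Big\rangle.
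\]
The first sum is at most $3N$ by \eqref{eq:value}. By Fact~\ref{fact:pinelis}, with probability at least $1-\delta$, the last two terms are $O(Z\sqrt{N\log(1/\delta)})$ simultaneously for all $\theta$. A suitable $N=O(Z^2\log(1/\delta))$ therefore ensures that $\frac1N\sum_i\ip\theta{\bar z_i}\le4$ on $\mathcal C$.

Return $\phi=\frac1N\sum_i\phi_{\theta_i}$. Since $\ip\theta{z(x,u)}$ is convex in $u$, we get $\E[\ind_\X\ip\theta{z(x,\phi(x))}]\le4$ for all $\theta\in\mathcal C$. Choosing $\theta=(w^{\otimes2},w^{\otimes2m})$ gives both claims.
\end{proof}

\noindent\textbf{Approximation with a testable error.}
The last lemma bounds the approximation error everywhere by a polynomial in $\|z\|^2$ with nonnegative coefficients. Its proof is in Appendix~\ref{app:approx}.

\begin{lemma}[Pointwise Error Bounds]\label{lem:approx}
Let $F$ be $(H,\Omega)$-band-limited on $\R^k$ and let $m\ge1$. For each $i\in\{1,2\}$ there is a polynomial $p$ of degree less than $m$ with $(F-p)^2\le\mathcal E_i$ on all of $\R^k$, where
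\begin{align*}
\mathcal E_1(z)&=H^2\Big(\frac{e\Omega\|z\|}m\Big)^{2m},\\
\mathcal E_2(z)&=4H^2e^{64\Omega}\bigg[\Big(\frac{e\|z\|}{16m}\Big)^{2m}+\exp(-2me^{-32\Omega})\sum_{j=0}^{4m}\frac{(\|z\|/8)^{2j}}{(2j)!}\bigg].
\end{align*}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:band}]
In case (a), condition on the conclusion of Lemma~\ref{lem:learn}. Soundness and completeness will follow from Theorem~\ref{thm:kernel} once we verify Assumption~\ref{ass:features} with accuracy $3\eps$. In all three cases $\E\|x\|^2\le2d$, so its first condition holds by Markov's inequality.

\medskip\noindent\textbf{Representation.} Fix $f(x)=g(Ux)$ in $\F$, with band-limited approximator $F$. Apply Lemma~\ref{lem:approx} with $\mathcal E=\mathcal E_1$ in cases (a) and (b), and with $\mathcal E=\mathcal E_2$ in case (c). Write $\mathcal E(z)=\sum_{j\le\ell}c_j\|z\|^{2j}$, where $c_j\ge0$. For $x\in\X$,
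\begin{equation}\label{eq:rep}
\big(f(x)-p(U\phi(x))\big)^2\le3\eps^2+3L^2\|U(x-\phi(x))\|^2+3\,\mathcal E(U\phi(x)).
\end{equation}
Here $p(U\phi(x))=\ip v{\psi(x)}$ for some $v$. The last two terms of \eqref{eq:rep} add up to $\ip{\psi(x)}{P\psi(x)}$, where $P$ is block diagonal with blocks $3L^2U^\top U$ and $3c_j(U^\top U)^{\otimes j}$.

\medskip\noindent\textbf{Expected Error.} We have $L^2\,\E[\ind_\X\|U(x-\phi(x))\|^2]\le4L^2k\eta^2=\eps^2$. It remains to bound $\Delta=\E[\ind_\X\,\mathcal E(U\phi(x))]$, for which we use \eqref{eq:norm}.

In case (a), Lemma~\ref{lem:learn} and the inequality $m\ge121\Omega^2n$ give
\[
\Delta\le4H^22^k\big(2e\Omega\sqrt{n/m}\big)^{2m}\le4H^22^k4^{-m}\le\eps^2.
\]
In case (b), we have $\E(w\cdot x)^{2m}\le(2m)^{2m/(1+\gamma)}$ and $2\sqrt2\,e<8$. Hence
\[
\Delta\le H^22^k\big(2\sqrt2\,e\,\Omega\,m^{-\gamma/(1+\gamma)}\big)^{2m}\le H^22^k4^{-m}\le\eps^2.
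\]
In case (c), we have $\E\|Ux\|^{2j}\le2^{k+j}(2j)^{2j}$ and $(2j)!\ge(2j/e)^{2j}$. Since $\sqrt2\,e/8<1/2$,
\[
\Delta\le4H^2e^{64\Omega}2^k\Big[4^{-m}+\exp(-2me^{-32\Omega})\sum_{j\ge0}4^{-j}\Big]\le\eps^2.
\]
So in every case $\E_\D\ip\psi{P\psi}\le6\eps^2\le(3\eps)^2$.

\medskip\noindent\textbf{Runtime.} In every case $\sum_jc_j\le H^2\ell^2$. Thus $\|P\|_F\le3L^2\sqrt k+3k^{\ell/2}H^2\ell^2$, and $|p|\le2H\ell$ on the unit ball.

A polynomial of degree at most $\ell$ that is bounded by $a$ on the unit ball of $\R^k$ has coefficients whose absolute values sum to at most $a(2(k+\ell))^{3\ell}k^{\ell/2}$ (see \cite[Appendix C]{CKLS25}, based on \cite{BBGK18}). Each monomial in $U\phi(x)$ is the inner product of $\psi(x)$ with a unit vector, so this sum bounds $\|v\|$.

Finally, $\|\phi\|\le\poly(d,L,M,1/\eps)$ on $\X$. Hence $A$ and $B$ are at most $(d\ell LHM/\eps)^{O(\ell)}$. The running time follows from Theorem~\ref{thm:kernel} and Lemma~\ref{lem:learn}.
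\end{proof}

\subsection{Applications}

To apply Theorem~\ref{thm:band} we smooth the target function. Lemma~\ref{lem:kernel} provides, for any $\Omega$, a random vector $\xi\in\R^k$ with $\E\|\xi\|\le\pi k/\Omega$ such that $\mathcal Sg(z)=\E\,g(z+\xi)$ is $(\|g\|_\infty,\Omega)$-band-limited for every bounded measurable $g$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clipping $g$ to $[-M,M]$ keeps it $L$-Lipschitz and increases neither loss, so we may assume $|g|\le M$. Then $\|g-\mathcal Sg\|_\infty\le\pi kL/\Omega$. Assumption~\ref{ass:band} therefore holds with $H=M$ and $\Omega=\pi kL/\eps$. Apply Theorem~\ref{thm:band} with $\eps/36$ in place of $\eps$, and note that $\ell\ge L/\eps$. For isotropic log-concave marginals, first rescale by the constant from Fact~\ref{fact:kls}.
\end{proof}

Lemma~\ref{lem:sigmoid} shows that sigmoid networks satisfy Assumption~\ref{ass:band} with $\Omega=O(kW^{t-2}\log(W/\eps))$. This gives the last column of Table~\ref{tab}.

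\begin{proof}[Proof of Corollary~\ref{cor:halfspaces}]
Let $\sign(w\cdot x-a)$, with $\|w\|=1$, be a halfspace with misclassification rate $\alpha$ on labels $y\in\{\pm1\}$. Take $k=1$, $\Omega=1/\eps$ and $F=\mathcal S[\sign(\cdot-a)]$. The variable $w\cdot x$ is isotropic and log-concave, so its density is at most $1$ \cite{LV07}. Therefore
\[
\E|\sign(w\cdot x-a)-F(w\cdot x)|\le2\Pr\big[|w\cdot x-a|\le|\xi|\big]\le4\pi\eps.
\]
The function $F$ is $(1,\Omega)$-band-limited, and it is $e\Omega$-Lipschitz by \eqref{eq:pw} and Cauchy's estimate. After rescaling by Fact~\ref{fact:kls}, the functions $F(w\cdot x)$ satisfy Assumption~\ref{ass:band}, and we are in case (a) with $\ell=O(\log(1/\eps)/\eps^2)$.

The proof of Theorem~\ref{thm:band} thus constructs a single map $\psi$ such that, for every such halfspace,
\[
\min_{\|v\|^2\le B}\E|y-\ip v{\psi(x)}|\le2\alpha+O(\eps).
\]
This is a convex Lipschitz problem. Stochastic gradient descent solves it to accuracy $\eps$ in $O(AB\eps^{-2}\log(1/\delta))$ steps and returns some $\hat p=\ip{\hat v}\psi$.

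We round as in \cite{KKMS08}. For $\tau$ uniform in $[-1,1]$, the classifier $\sign(\hat p-\tau)$ has expected error at most $\frac12\E|y-\hat p|\le\alpha+O(\eps)$. Choose the best $\tau$ on a fresh sample, and rescale $\eps$.
\end{proof}

\appendix

\section{Polynomial Approximations of Neural Networks}\label{app:approx}

\subsection{From Band-Limited Functions to Polynomials}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
For the first bound, let $p$ be the Taylor polynomial of $F$ at $0$ of degree $m-1$, and fix $z\ne0$. Apply Cauchy's estimate to $\zeta\mapsto F(\zeta z)$ on circles of radius $m/(\Omega\|z\|)$. By \eqref{eq:pw}, the $m$th derivative of this function at any real point is at most $m!\,H(e\Omega\|z\|/m)^m$ in absolute value. Taylor's theorem gives the claim.

For the second bound we map the disc conformally onto a strip, in the spirit of the complex-analytic arguments of \cite{BK25,KW25}. Put $a=\|z\|/16$, and let $\zeta(u)=\operatorname{artanh}(u)/(16\Omega)$ for $|u|<1$. Since $|\im\operatorname{artanh}u|\le\arctan|u|\le|u|$, the bound \eqref{eq:pw} gives $|F(\zeta(u)z)|\le He^{a|u|}$.

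Expand $F(\zeta(u)z)=\sum_jp_j(z)u^j$. Because $\zeta(0)=0$, each $p_j$ is a real polynomial of degree at most $j$. Cauchy's estimate gives
\[
|p_j(z)|\le H\varrho^{-j}e^{a\varrho}\qquad(0<\varrho\le1).
\]
Let $u_0=\tanh(16\Omega)$, so that $\zeta(u_0)=1$ and $1-u_0\ge e^{-32\Omega}$. Define $p=\sum_{j<m}u_0^jp_j$.

If $a>m$, take $\varrho=m/a$. Then $|p_j(z)|\le H(ea/m)^m$ for all $j<m$. Summing, and using $|F|\le H$, we get $|F(z)-p(z)|\le2He^{32\Omega}(ea/m)^m$.

If $a\le m$, take $\varrho=1$. Then
\[
|F(z)-p(z)|\le\frac{He^au_0^m}{1-u_0}\le He^{32\Omega}\exp(-me^{-32\Omega})\,e^a.
\]
Moreover, $e^{2a}\le2\cosh(2a)\le4\sum_{j\le4m}(2a)^{2j}/(2j)!$. The last inequality holds because the omitted terms of the series for $\cosh$ sum to at most $\sum_{j>4m}(e/4)^{2j}<1$. In both cases $(F(z)-p(z))^2\le\mathcal E_2(z)$.
\end{proof}

\subsection{From Networks to Band-Limited Functions}

The following is a standard Jackson-type kernel; compare \cite{NS64}.

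\begin{lemma}\label{lem:kernel}
For every $k\ge1$ and $\Omega>0$, there is a random vector $\xi\in\R^k$ with $\E\|\xi\|\le\pi k/\Omega$ whose density has Fourier transform supported in the ball of radius $\Omega$.
\end{lemma}

\begin{proof}
Let $a=\Omega/(2\sqrt k)$ and $b(\omega)=\cos(\pi\omega/(2a))\,\ind_{|\omega|\le a}$. Give $\xi$ independent coordinates, each with density proportional to $|\hat b|^2$. The Fourier transform of the joint density is supported in $[-2a,2a]^k$, which lies in the ball of radius $\Omega$. By Plancherel's theorem, $\E\xi_i^2=\|b'\|_2^2/\|b\|_2^2=\pi^2k/\Omega^2$. Hence $\E\|\xi\|^2=\pi^2k^2/\Omega^2$.
\end{proof}

\begin{lemma}\label{lem:sigmoid}
Sigmoid networks of depth $t$ satisfy Assumption~\ref{ass:band} with $L=W^{t-1}$, $H=W+1$ and $\Omega=2\pi krW^{t-2}$, where $r=\lceil\log_2(W/\eps)\rceil$.
\end{lemma}

\begin{proof}
Choose $U$ whose row space contains the first-layer weights, and put $g(z)=f(U^\top z)$. On the strip $|\im\zeta|\le\pi/2$ we have $|\sigma(\zeta)|\le1$ and $|\sigma'(\zeta)|=|\sigma(\zeta)\sigma(-\zeta)|\le1$. Hence $|\im\sigma(\zeta)|\le|\im\zeta|$ there.

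Suppose $\|\im z\|\le W^{2-t}$. By induction on $i$, the entries of $f_i(U^\top z)$ have imaginary part at most $W^{i+1-t}\le1$ in absolute value, for all $i\le t-1$. So $g$ is holomorphic and bounded by $W$ on this tube.

Let $z$ be real and let $u_1,\dots,u_r$ be real unit vectors. Cauchy's estimate for $g(z+\sum_i\zeta_iu_i)$ on the polydisc $|\zeta_i|\le W^{2-t}/r$ gives $|\partial_{u_1}\cdots\partial_{u_r}g(z)|\le W(rW^{t-2})^r$. Up to sign, $(I-\mathcal S)^rg$ is the expected $r$-fold finite difference of $g$ along independent copies of $\xi$. Therefore
\[
\|(I-\mathcal S)^rg\|_\infty\le W\big(rW^{t-2}\pi k/\Omega\big)^r=W2^{-r}\le\eps.
\]
The function $F=g-(I-\mathcal S)^rg$ is a linear combination of $\mathcal Sg,\dots,\mathcal S^rg$ and is bounded by $W+1$. So it is $(W+1,\Omega)$-band-limited.
\end{proof}

\section{Optimality of the Exponent}\label{app:lower}

An SQ algorithm accesses $\D$ and $\D'_x$ only by asking for expectations of $[-1,1]$-valued functions. Each answer may be perturbed adversarially by up to the tolerance of the query. With the explicit features of Section~\ref{sec:unbounded}, Algorithm~\ref{alg:kernel} needs only estimates of $\Sigma$, $\Sigma'$, $b$ and $\Pr_{\D'}[x\notin\X]$, and Lemma~\ref{lem:learn} needs only estimates of the $\bar z_i$. Our upper bounds can therefore be implemented in this model.

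We first construct a distribution on $\R^k$ that matches many Gaussian moments but is concentrated near a sparse lattice. In the next lemma, expectations are over $z\sim\mathcal N(0,I_k)$.

\begin{lemma}\label{lem:lattice}
Let $r>0$, $\Omega=k/(20er)$ and $m=\lfloor\Omega^2/16\rfloor$, and suppose that $\Omega^2\ge20k$. There are a bounded function $\rho\ge0$ and a $1$-Lipschitz function $g_0:\R^k\to[0,r]$ such that
\begin{enumerate}
\item $\E[\rho\,p]=\E[p]$ for every polynomial $p$ of degree at most $m$;
\item $\E[g_0^2]\le(0.45\,r)^2$ and $\E[\rho\,g_0^2]\ge(0.9\,r)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa_k\le(2\pi e/k)^{k/2}$ be the volume of the unit ball. By the Minkowski--Hlawka theorem \cite{CS99}, $\R^k$ has a lattice packing of density at least $2^{-k}$. Equivalently, there is a lattice $\Gamma$ with minimum distance $\Omega$ and $\det\Gamma\le\kappa_k\Omega^k$. Let $\Lambda=2\pi\Gamma^*$, where $\Gamma^*$ is the dual lattice. Let $S_1$ and $S_2$ be the sets of points within distance $r$ and $2r$ of $\Lambda$. The fraction of space covered by $S_2$ is at most
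\[
\frac{\kappa_k(2r)^k}{\det\Lambda}\le\kappa_k^2\Big(\frac{r\Omega}\pi\Big)^k\le\Big(\frac{2er\Omega}k\Big)^k\le\frac1{10}.
\]

\emph{Periodic functions are nearly invisible to low degrees.} Let $\Theta\ge0$ be bounded and $\Lambda$-periodic, with average $\bar\Theta\le1$ over a fundamental domain. We claim that
\begin{equation}\label{eq:periodic}
\big|\E[(\Theta-\bar\Theta)\,p]\big|\le\tfrac1{10}\,\E|p|\qquad\text{whenever }\deg p\le m.
\end{equation}
The Fourier coefficients of $\Theta$ are indexed by $\Gamma$ and have modulus at most $1$. By Poisson summation, the left side of \eqref{eq:periodic} is at most $\sum_{\omega\in\Gamma\setminus\{0\}}|\E[e^{i\omega\cdot z}p]|$.

The Hermite component of $e^{i\omega\cdot z}$ of degree $j$ has squared norm $e^{-\|\omega\|^2}\|\omega\|^{2j}/j!$. Also $\sum_{j\le m}\|\omega\|^{2j}/j!\le4^me^{\|\omega\|^2/4}$. Hence $|\E[e^{i\omega\cdot z}p]|\le2^me^{-3\|\omega\|^2/8}\|p\|_2$. Gaussian hypercontractivity gives $\|p\|_2\le e^m\E|p|$ \cite[Chapters 9 and 11]{OD14}.

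By a volume argument, at most $(2j+3)^k$ points of $\Gamma$ have norm in $[j\Omega,(j+1)\Omega)$. For $j\ge1$ we have $(2j+3)^k\le5^{jk}\le e^{j^2\Omega^2/8}$, and also $(2e)^m\le e^{\Omega^2/8}$. So \eqref{eq:periodic} follows from
\[
(2e)^m\sum_{j\ge1}(2j+3)^ke^{-3j^2\Omega^2/8}\le\sum_{j\ge1}e^{-j^2\Omega^2/8}\le\frac1{10}.
\]

\emph{Matching the moments exactly.} Let $\Theta$ be the multiple of $\ind_{S_1}$ with $\bar\Theta=1$. By \eqref{eq:periodic} and the Hahn--Banach theorem, there is a function $\zeta$ with $|\zeta|\le0.1$ such that $\E[(\Theta-1)p]=\E[\zeta p]$ whenever $\deg p\le m$. Put $\rho=(\Theta-\zeta+0.1)/1.1$. Then $\rho\ge\Theta/1.1\ge0$, and the first property holds.

Let $g_0(z)=\max\{0,\,r-\operatorname{dist}(z,S_1)\}$. This function equals $r$ on $S_1$ and vanishes outside $S_2$. Applying \eqref{eq:periodic} with $p=1$ to $\ind_{S_2}$ and to $\Theta$ gives $\Pr[z\in S_2]\le0.2$ and $\E[\rho\,\ind_{S_1}]\ge0.9/1.1$. These imply the second property.
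\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:lattice} with $r=4\eps/L$, so that $\Omega=kL/(80e\eps)$. For $c$ small enough, we have $\Omega^2\ge20k$ and $4\eps\le1$. Let $\chi=\E(\rho-1)^2$, which does not depend on $d$, and let $\tau=d^{-(m+1)/10}$. Since $m+1\ge\Omega^2/16$, it suffices to rule out algorithms that make at most $2^{d^{1/5}}$ queries, all of tolerance at least $\tau$.

\medskip\noindent\textbf{The Hard Family.} Draw $N=\lceil2^{d^{1/4}}\rceil$ independent uniformly random matrices $U_i\in\R^{k\times d}$ with orthonormal rows. For $i\ne j$, each entry of $U_iU_j^\top$ exceeds $d^{-1/3}$ in absolute value with probability at most $2\exp(-d^{1/3}/2)$. For large $d$, a union bound lets us fix the matrices so that $\|U_iU_j^\top\|_{\mathrm{op}}\le kd^{-1/3}\le d^{-1/4}$ for all $i\ne j$.

Let $\mu_i$ have density $\rho(U_ix)$ with respect to $\mathcal N(0,I_d)$, and put $\xi_i(x)=\rho(U_ix)-1$. In the rest of the proof, unlabeled expectations are Gaussian. The function $\rho-1$ has no Hermite component of degree at most $m$. If $C_a$ is its orthonormal Hermite coefficient tensor of degree $a$, then for $i\ne j$ and large $d$,
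\[
|\E[\xi_i\xi_j]|=\Big|\sum_{a>m}\ip{C_a}{(U_iU_j^\top)^{\otimes a}C_a}\Big|\le\chi\,d^{-(m+1)/4}\le\tau^2/2.
\]
Fix a query $q:\R^d\to[-1,1]$, and let $I=\{i:\E[q\,\xi_i]>\tau\}$. By Cauchy--Schwarz,
\[
|I|^2\tau^2\le\E\Big(\sum_{i\in I}\xi_i\Big)^2\le|I|\chi+|I|^2\tau^2/2,
\]
so $|I|\le2\chi/\tau^2$. The same holds for $-q$. Thus the Gaussian expectation of $q$ is a valid answer for all but $4\chi/\tau^2$ of the distributions $\mu_i$.

\medskip\noindent\textbf{The Reduction.} Let all training labels be $0$, so that $\opt=0$. Run the algorithm with a Gaussian test marginal and exact answers. By completeness, it accepts with probability at least $0.9$.

For a uniformly random $i$, the probability that some answer in this run is invalid for $\mu_i$ is at most $2^{d^{1/5}}\cdot4\chi/(\tau^2N)=o(1)$. So there is an $i$ for which the algorithm accepts the test marginal $\mu_i$ with probability at least $0.8$, against the oracle that gives the Gaussian answer whenever it is valid.

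Let $f(x)=L\,g_0(U_ix)$. Both $f$ and $-f$ belong to $\J_{k,L}$ and take values in $[-1,1]$. By Lemma~\ref{lem:lattice}, $\|f\|_\D\le1.8\eps$ and $\|f\|_{\mu_i}\ge3.6\eps$.

Consider the two test distributions with marginal $\mu_i$ and labels $f(x)$ and $-f(x)$, respectively. The algorithm behaves identically on them, and $\lambda\le1.8\eps$ for each. By soundness, with probability at least $0.6$ it returns an $h$ satisfying both $\|h-f\|_{\mu_i}\le2.8\eps$ and $\|h+f\|_{\mu_i}\le2.8\eps$. The triangle inequality then gives $\|f\|_{\mu_i}\le2.8\eps$, a contradiction.
\end{proof}

\end{document}
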